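\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\un}{\mathsf{n}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\lea}{\lessapprox}

\title[Sums of squares beyond the exponent $2/3$]{Sums of squares in totally real fields beyond the exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

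\begin{document}

\begin{abstract}
We combine the spectral theory of Hilbert-Maass forms with the circle method to study the self-correlation of the number of representations as a sum of two squares in a totally real field. We obtain the error exponent $2/3-1/1500$ in every degree. The exponent previously known for real quadratic fields was $3/4$.
\end{abstract}

\maketitle

\section{Introduction}

Write $r(n)$ for the number of ways of expressing $n$ as a sum of two squares. Its mean value is the subject of the Gauss circle problem, and its self-correlation
\begin{equation}\label{corre}
 \sum_{n\le x}r(n)r(n+1)=8x+O(x^{2/3})
\end{equation}
is a case of the circle problem in the hyperbolic plane \cite[Ch.\,12]{Iw}. The exponent $2/3$, due to Selberg, is what results from taking absolute values in the spectral expansion, and the true exponent is believed to be $1/2$. In the hyperbolic circle problem a power of the logarithm has been saved for Heegner points of different discriminants \cite{CCLR}, and much stronger bounds hold for almost all pairs of points when the group is cocompact \cite{CD} (see \cite{CDK} for $\SL_n(\Z)$). These results do not apply to \eqref{corre}, where both points are $i$.

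Let now $F$ be a totally real field of degree $d$ with ring of integers $\OO$, and let $\lambda_1,\dots,\lambda_d$ be the conjugates of $\lambda\in F$. Put
\[
 r(\lambda)=\#\{(x,y)\in\OO^2\,:\,x^2+y^2=\lambda\}
 \qquad\text{and}\qquad
 N_F(\bV)=\sum_{\substack{\lambda\in\OO\\ 0\le\lambda_j<V_j}}r(\lambda)r(\lambda+1),
\]
where $\bV=(V_1,\dots,V_d)$. For $d=2$, Chamizo and Miatello \cite{CM} identified $N_F$ with the counting function of an orbit of a Hilbert modular group $\Gamma$ and proved
\begin{equation}\label{cm}
 N_F(V_1,V_2)=C_FV_1V_2+O\big((V_1V_2)^{3/4}\big)\qquad\text{as }V_1,V_2\to\infty.
\end{equation}
When $V_2<1$ and $V_1V_2^2\to\infty$ they obtained the error term $O(V_1^{3/4}V_2^{1/2})$, to which another term has to be added if $\Gamma$ has exceptional eigenvalues. Their work builds on that of Bruggeman, Grunewald and Miatello \cite{BGM}, which gives the exponent $(d+1)/(d+2)$ for $V_1=\dots=V_d$. This exponent tends to $1$ with the degree.

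In this paper we remove the dependence on the degree and then go below Selberg's exponent. We abbreviate
\[
 X=\prod_{j=1}^dV_j,\qquad X_+=\prod_{j=1}^d\max(1,V_j)
 \qquad\text{and}\qquad
 C_F=\frac{2(4\pi)^d}{|\Gamma\backslash\HH^d|},
\]
with $\Gamma$ as in \S\ref{s_arith}. For $d=2$ this is the constant in \eqref{cm}, evaluated in \cite{CM} in terms of a character sum.

\begin{theorem}\label{main1}
 Let $F$ be a totally real field. Uniformly for $V_1,\dots,V_d\ge1$,
 \[
  N_F(\bV)=C_FX+O\big(X^{2/3-1/1500}\big).
 \]
 In particular, the exponent $3/4$ in \eqref{cm} can be replaced by $0.666$.
\end{theorem}

Our second result allows some sides of the box to shrink.

\begin{theorem}\label{main2}
 For every $\epsilon>0$, uniformly for $V_1,\dots,V_d>0$ with $X^2\ge X_+$,
 \[
  N_F(\bV)=C_FX+O\big(X^{1/3}X_+^{1/3+\epsilon}\big).
 \]
 In particular, for $d=2$, $0<V_2<1$ and $V_1V_2^2\ge1$ the error term is $O\big(V_1^{2/3+\epsilon}V_2^{1/3}\big)$.
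\end{theorem}

{\sc Remark}.
Both theorems are unconditional, and the implied constants depend only on $F$ and $\epsilon$. The proofs do not exclude $F=\Q$. Apart from the factor $V_1^\epsilon$, Theorem~\ref{main2} gains $(V_1V_2^2)^{1/12}$ over what is proved in \cite{CM} in the absence of exceptional eigenvalues. One expects the exponent $1/2+\epsilon$ in Theorem~\ref{main1}, and we are far from proving it.

\medskip

Instead of smoothing the box once, we cut it into pieces lying at relative distance $1/T_j$ from its $j$-th upper face, with independent dyadic parameters $T_j$. Write $T=T_1\cdots T_d$. In the setting of Theorem~\ref{main1}, the error from a piece is roughly at most $X/T$ by the divisor bound and at most $(XT)^{1/2}+X^{5/8}$ by spectral theory. The exceptional eigenvalues are controlled with the counting argument of Sarnak and Xue \cite{SX} (see \cite{KeSa} for related work on products of half-planes). This gives the exponent $2/3$, and also Theorem~\ref{main2}.

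To go further we need cancellation when $T$ is close to $X^{1/3}$. Here we use Jutila's circle method \cite{Ju} with factorable moduli, a device employed by Munshi \cite{Mu}. After Voronoi summation we face a sum of Kloosterman fractions $e(\bar b/q)$ against the product of two functions whose frequencies lie near a parabola in each coordinate. Locally such functions have few degrees of freedom, so their product cannot correlate with a random weight (compare \cite{Bou}). By a trace computation, the only randomness we need is cancellation in products of four neighbouring fractions. This is supplied by the $q$-analogue of van der Corput's method \cite{HB}, \cite{GR}.

\section{Notation and basic facts}

We regard $F$ as a subset of $\R^d$ and denote its different by $\mathfrak d$. Products, quotients, roots, absolute values and inequalities between vectors (including $\ll$ and $\asymp$) are understood coordinate by coordinate, and scalars are identified with constant vectors. We put
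\[
 \N x=\prod_j|x_j|\qquad\text{and}\qquad e(x)=\exp\Big(2\pi i\sum_jx_j\Big).
\]
A bold capital is a vector with positive coordinates, and the same letter in italics is its norm. Thus $T=\N\bT$; the exception is $X=\N\bV$. Boxes have sides parallel to the axes. The number $\epsilon>0$ is fixed and small in terms of $d$. We write $A\lea B$ for $A\ll X_+^{C\epsilon}B$, with $C$ depending only on $d$.

The following facts will be used constantly.

\begin{lemma}\label{basic}
 Let $\mathfrak a$ be a fractional ideal.

 {\rm(i)} A box of volume $v$ contains $O(1+v/\N\mathfrak a)$ points of any translate of $\mathfrak a$. If it contains the origin, it contains $O(v/\N\mathfrak a)$ nonzero points of $\mathfrak a$.

 {\rm(ii)} The equation $x^2+y^2=\lambda$ has $O_{\mathfrak a}\big((1+\N\lambda)^\epsilon\big)$ solutions $x,y\in\mathfrak a$.
\end{lemma}

\begin{proof}
 A box of volume less than $\N\mathfrak a$ cannot contain two points congruent modulo $\mathfrak a$, and (i) follows by slicing. In (ii) we may assume $\mathfrak a=\OO$ and $\lambda\ne0$. Then $x+iy$ generates an ideal of $F(i)$ dividing $\lambda$. By Kronecker's theorem, two solutions giving the same ideal differ by a root of unity.
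\end{proof}

For fixed $\mathfrak a$, the nonzero $m\in\mathfrak a$ with $|m|\le\bM$ satisfy $|m|\gg\bM/M$. Hence they fall into $O(\log^d(2+M))$ dyadic ranges, and
\begin{equation}\label{dyad}
 \sum_{0\ne m\in\mathfrak a,\ |m|\le\bM}(\N m)^{-a}\ll M^{1-a}\log^d(2+M)\qquad\text{for }0\le a\le1.
\end{equation}

On the upper half-plane $\HH$ we use $d\mu=y^{-2}dxdy$ and $u(z,w)=|z-w|^2/(4\Im z\,\Im w)$. The Selberg transform of $k$ is
\[
 h(t)=\int_{\HH}k\big(u(z,i)\big)y^{1/2+it}\,d\mu(z).
\]
It satisfies $h(i/2)=4\pi\int_0^\infty k$, it takes convolutions of radial functions to products, and it takes $-\big(u(1+u)k'\big)'$ to $(\frac14+t^2)h(t)$, see \cite[Ch.\,1]{Iw}. Let $\mathcal T=[0,\infty)\cup i(0,1/9]$. By \cite[Lemma~2.4]{Ch} (see also \cite[\S6]{CM}), the transform $h_V$ of the characteristic function of $[0,V]$ satisfies, for $t\in\mathcal T$,
\begin{equation}\label{hV}
 h_V(t)\ll
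 \begin{cases}
  V^{1/2}(1+t)^{-3/2}\log(2V)&\text{if $V\ge1$ and $t$ is real},\\
  V^{1/2+|t|}\log(2V)&\text{if $V\ge1$ and $t$ is imaginary},\\
  V(1+|t|V^{1/2})^{-3/2}&\text{if }V\le1.
 \end{cases}
\end{equation}

\section{An arithmetic lemma and a dissection}\label{s_arith}

Let $\Gamma$ be the image in $\mathrm{PSL}_2(\R)^d$ of the congruence subgroup formed by the matrices $\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)\in\SL_2(\OO)$ with $a+a',\,b+c\in2\OO$. The parametrization in the next proof is that of \cite[\S3]{CM}.

\begin{lemma}\label{alemma}
 There is a positive measure $\nu$ on $\mathcal T^d$ such that, for $k_j\in C_c^\infty\big([0,\infty)\big)$ with Selberg transforms $h_j$,
 \[
  \sum_{\lambda\ge0}r(\lambda)r(\lambda+1)\prod_jk_j(\lambda_j)
  =C_F\prod_j\int_0^\infty k_j+\int\prod_jh_j(t_j)\,d\nu(t).
 \]
\end{lemma}

\begin{proof}
 The solutions of $x_1^2+x_2^2=x_3^2+x_4^2+1$ in $\OO$ correspond bijectively to the above matrices through
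 \[
  \gamma=\begin{pmatrix}x_1+x_3&x_4+x_2\\x_4-x_2&x_1-x_3\end{pmatrix},
 \]
 and $u(\gamma i,i)=x_3^2+x_4^2$ in each embedding. So the left-hand side is $2\sum_{\gamma\in\Gamma}\prod_jk_j(u(\gamma_ji,i))$. This automorphic kernel has an absolutely convergent spectral expansion \cite[\S4.2]{BGM}. Since it is evaluated on the diagonal, the coefficients of $\prod h_j(t_j)$ are nonnegative. The constant eigenfunction gives the first term. The remaining spectral parameters lie in $\mathcal T^d$ by the bound of Kim and Shahidi \cite{KiSh}.
\end{proof}

Let $A_0=\lceil200/\epsilon\rceil$. Fix a real $\varphi\in C_c^\infty\big((-1/2,0)\big)$ with $\int\varphi=1$ and $\int u^k\varphi(u)\,du=0$ for $1\le k\le A_0$. With $\Phi(u)=\int_u^\infty\varphi$, define
\[
 w_1(u)=\Phi(u-1),\qquad
 w_{2^k}(u)=\Phi\big(2^k(u-1)\big)-\Phi\big(2^{k-1}(u-1)\big)\quad(k\ge1).
\]
On $[0,\infty)$ these functions add up to the characteristic function of $[0,1)$, the sum of their absolute values is bounded, and $w_{2^k}$ is supported in $[1-2^{-k},1]$. Integration by parts shows that $\int_0^\infty w_1=1$ and that, for $k\ge1$, the moments of $w_{2^k}$ of order less than $A_0$ vanish. For $\bT\in\{1,2,4,\dots\}^d$ put
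\[
 S(\bT)=\sum_{\lambda\ge0}r(\lambda)r(\lambda+1)\prod_jw_{T_j}(\lambda_j/V_j).
\]

\begin{lemma}\label{dissect}
 For $1\le T_0\le X$ we have $N_F(\bV)-\sum_{T\le T_0}S(\bT)\lea X/T_0$.
\end{lemma}

\begin{proof}
 If $T>T_0$ there is a dyadic $\bT'\le\bT$ with $T_0<T'\le2T_0$. Hence all the $\lambda$ occurring in the omitted sums lie in $O(\log^d(2T_0))$ boxes $\bV-\bV/\bT'\le\lambda\le\bV$, each of volume at most $X/T_0$. Apply Lemma~\ref{basic}.
\end{proof}

\section{A spectral bound}

We first show that exceptional parameters are rare when the other coordinates are large.

\begin{lemma}\label{density}
 Let $J\subset\{j:V_j\ge1\}$, let $U_j\ge1$ for $j\notin J$, and put $U=\prod_{j\notin J} U_j$. Let $\mathcal E$ be the set of $t\in\mathcal T^d$ with $t_j$ imaginary for $j\in J$ and $|t_j|\le U_j$ for $j\notin J$. Then
 \[
  \int_{\mathcal E}\prod_{j\in J}V_j^{|t_j|}\,d\nu(t)\lea U^2\big(1+X_+/U^4\big)^{1/8}.
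 \]
\end{lemma}

\begin{proof}
 Choose $1\le Y_j\le V_j$ for $j\in J$ with product $Y=\min(U^4,\prod_{j\in J}V_j)$. Since $|t_j|<1/8$ for $j\in J$, it is enough to prove
 \begin{equation}\label{dens2}
  \int_{\mathcal E}\prod_{j\in J}Y_j^{|t_j|}\,d\nu(t)\lea U^2.
 \end{equation}
 We apply Lemma~\ref{alemma} taking as $k_j$ the hyperbolic convolution of a smooth function $b_j\ge0$ with itself. Then $h_j\ge0$ on $\mathcal T$.

 For $j\notin J$ let $b_j\ll U_j^2$ have mass one and support in $u\le c/U_j^2$, with $c$ small. Then $h_j(t)\gg1$ for $|t|\le U_j$, and $k_j\ll U_j^2$ is supported in $u\ll U_j^{-2}$.

 For $j\in J$ let $b_j\le Y_j^{-1/4}$, with equality for $u\le Y_j^{1/2}$, be supported in $u\le2Y_j^{1/2}$. The region $|x|\le1/2$, $1/2\le yY_j^{1/2}\le1$ shows that its transform is $\gg Y_j^{|t|/2}$ for imaginary $t$, so $h_j(t)\gg Y_j^{|t|}$. The intersection of two discs of radius $\varrho$ with centres at distance $l$ has area $O(e^{\varrho-l/2})$. Indeed, in Fermi coordinates along the line of the centres, where $d\mu=\cosh s'\,ds\,ds'$, it is given by $\cosh s'\cosh(|s|+l/2)\le\cosh\varrho$. Therefore $k_j(u)\ll(1+u)^{-1/2}$, and $k_j$ is supported in $u\ll Y_j$.

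 By positivity, the integral in \eqref{dens2} is bounded by a multiple of the sum over $\lambda$. The term $\lambda=0$ is $O(U^2)$. By Lemma~\ref{basic} and a dyadic subdivision in the coordinates $j\in J$, the others give $\lea U^2\cdot Y^{1/2}U^{-2}\le U^2$.
\end{proof}

\begin{proposition}\label{spectral}
 Suppose $Z=X^2/X_+\ge1$ and $T\le X_+$. Let $\mathcal M=C_FX$ if $T=1$ and $\mathcal M=0$ otherwise. Then
 \[
  S(\bT)-\mathcal M\lea X_+^{1/2}\big(T^{1/2}+Z^{1/8}\big).
 \]
\end{proposition}

\begin{proof}
 Apply Lemma~\ref{alemma} to $k_j(u)=w_{T_j}(u/V_j)$. The first term is $\mathcal M$. Put $v_j=\min(1,V_j)$ and $v=\prod v_j$, so that $X=X_+v$ and $Z=X_+v^2$.

 We have $h_j=-\int k_j'(y)h_y\,dy$, where $k_j'$ is supported in $[V_j/2,V_j]$ and has bounded $L^1$ norm. Hence $h_j$ satisfies \eqref{hV} with $V=V_j$. The same argument applied to $\big(u(1+u)k_j'\big)'$ bounds $(\frac14+t^2)h_j$, with an extra factor $T_j^2/v_j$. So, if $t$ is real or $V_j<1$,
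 \[
  h_j(t)\lea(V_jv_j)^{1/2}\big(1+|t|v_j^{1/2}\big)^{-3/2}\big(1+|t|v_j^{1/2}/T_j\big)^{-2}.
 \]
 Split the spectrum according to the set $J$ of indices with $V_j\ge1$ and $t_j$ imaginary, and to the dyadic sizes $U_j$ of $1+|t_j|v_j^{1/2}$ for $j\notin J$. By Lemma~\ref{density} each part contributes
 \[
  \lea X_+^{1/2}v\,U^{-3/2}\cdot\frac{U^2}{v}\Big(1+\frac Z{U^4}\Big)^{1/8}\prod_{j\notin J}\Big(1+\frac{U_j}{T_j}\Big)^{-2}.
 \]
 Since $U^{1/2}(1+Z/U^4)^{1/8}\le U^{1/2}+Z^{1/8}$, summing over the $U_j$ gives the result.
\end{proof}

\section{The theta series in short boxes}

From now on, except in the final deduction of the theorems, $\bV\ge1$, $X$ is large, and we use the notation
\[
 \Theta=X^{1/1495},\qquad\bH=\bV/\bT,\qquad D=H/T^2=X/T^3,\qquad\eta=\Theta^{-1}D^{-1/3}.
\]
We assume
\begin{equation}\label{range}
 \Theta^{-3}\le D\le\Theta^6,\qquad\text{that is,}\qquad X^{1/3}\Theta^{-2}\le T\le X^{1/3}\Theta.
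\end{equation}
Then $\Theta^{-3}\le\eta\le1$. Quantities that are $O(X^{-100})$ are called negligible. Our goal is the following estimate, whose proof is completed in \S\ref{s_proof}.

\begin{proposition}\label{critical}
 Under \eqref{range} we have $S(\bT)\lea\eta H=X^{2/3}/\Theta$.
\end{proposition}

Let $\vartheta(z)=\sum r(\lambda)e(\lambda z)$ for $z\in\HH^d$. If $g\in\SL_2(\R)^d$ has bottom row $(c,c')$, put $j(g,z)=cz+c'$ and $(\vartheta|g)(z)=\vartheta(gz)\prod_j(c_jz_j+c'_j)^{-1}$. We need two classical facts.

The first is the transformation theory of theta series \cite{Sh}. There is a principal congruence subgroup $\Gamma_1\subset\SL_2(\OO)$ with $\vartheta|\gamma=\vartheta$ for $\gamma\in\Gamma_1$. Moreover, for each $\sigma\in\SL_2(F)$ we have $(\vartheta|\sigma)(z)=\sum_{x,y}c_\sigma(x,y)e((x^2+y^2)z)$, where $x,y$ run over a fractional ideal and $c_\sigma$ is bounded. Thus
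\[
 (\vartheta|\sigma)(z)=\sum_{m\ge0}r_\sigma(m)e(mz)\qquad\text{with}\quad r_\sigma(m)\ll(1+\N m)^\epsilon.
\]

The second is reduction theory \cite[Ch.\,I, \S2]{Fr}. There is a finite set $\Sigma\subset\SL_2(F)$ such that for every $z\in\HH^d$ there are $\rho\in\Gamma_1\Sigma$ and $Y\in\{1,2,4,\dots\}$ with
\begin{equation}\label{height}
 \Im(\rho^{-1}z)\asymp Y^{1/d}.
\end{equation}
We fix a measurable choice of $\rho$ and $Y$, and call $Y$ the \emph{height} of $z$.

We may assume that $\sigma_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ is in $\Sigma$. Fix a positive integer $n$ such that, for all $\sigma\in\Sigma$, the entries of $\sigma$ and the support of $r_\sigma$ lie in $n^{-1}\OO$, and the principal congruence subgroup $\Gamma(n)$ is contained in $\Gamma_1\cap\sigma^{-1}\Gamma_1\sigma$.

\medskip

Any $W\in C_c^\infty(\R^d)$ can be written as $W(u)=\int e(u(\upsilon+i))\widetilde W(\upsilon)\,d\upsilon$ with $\widetilde W$ in the Schwartz class. We associate with it the function
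\[
 G(g)=\int_{\R^d}(\vartheta|g)(\upsilon+i)\widetilde W(\upsilon)\,d\upsilon,
\]
which is left $\Gamma_1$-invariant. For $q,b,\beta\in\R^d$ with $\N q\ne0$, put
\[
 \un(\beta)=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad
 g(q,b,\beta)=\begin{pmatrix}b&1/q\\-q&0\end{pmatrix}\un(\beta),\qquad
 G^\sigma(q,b,\beta)=G\big(\sigma g(q,b,\beta)\big).
\]
We abbreviate $G(\un(\alpha))$ to $G(\alpha)$, so that $G(\alpha)=\sum r(\lambda)W(\lambda)e(\lambda\alpha)$. If $\rho=\left(\begin{smallmatrix}a&*\\q&b\end{smallmatrix}\right)\in\Gamma_1\sigma$ and $q\ne0$, then $\un(a/q+\beta)=\rho\,g(q,b,\beta)$, whence
\begin{equation}\label{flip}
 G(a/q+\beta)=G^\sigma(q,b,\beta).
\end{equation}
Here $\sigma$, $q$ and the class of $b$ modulo $nq\OO$ determine $a/q$ modulo $\OO$. Indeed, multiplying $\rho$ on the right by $\un(t)$, $t\in n\OO$, changes $b$ into $b+qt$ and preserves $a/q$, and two elements of $\Gamma_1\sigma$ with the same bottom row differ by an integral translation on the left.

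\begin{lemma}[Voronoi formula]\label{voronoi}
 We have
 \[
  G^\sigma(q,b,\beta)=\frac{(2\pi i)^d}{\prod_jq_j}\sum_{m\ge0}r_\sigma(m)e(-mb/q)\,\mathcal J\big(\sqrt m/|q|,\beta\big),
 \]
 where $\mathcal J(y,\beta)=\int_{u\ge0}W(u)e(\beta u)\prod_jJ_0(4\pi y_j\sqrt{u_j})\,du$.
\end{lemma}

\begin{proof}
 With $\zeta=\upsilon+i+\beta$, the matrix $g(q,b,\beta)$ maps $\upsilon+i$ to $-b/q-1/(q^2\zeta)$, with automorphy factor $-q\zeta$. In each coordinate
 \[
  (-q\zeta)^{-1}e\Big(\frac{-m}{q^2\zeta}\Big)=\frac{2\pi i}q\int_0^\infty e(\zeta u)J_0\big(4\pi\sqrt{mu}/|q|\big)\,du.
 \]
 We can integrate the Fourier series of $\vartheta|\sigma$ term by term against $\widetilde W$, because the sum of the absolute values grows polynomially in $\upsilon$.
\end{proof}

We call $W$ \emph{admissible} if $W(u)=\prod_j\omega_j\big((u_j-\widetilde V_j)/H_j\big)$, where $\widetilde\bV\asymp\bV$ and the $\omega_j$ lie in a fixed bounded subset of $C_c^\infty(\R)$. Then $\mathcal J$ is a product of $d$ one-dimensional integrals.

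\begin{lemma}\label{bessel}
 Let $W$ be admissible. Each factor of $\mathcal J$ satisfies the following bounds for all $A,k\ge0$. In this lemma and its proof the subscript $j$ is dropped everywhere.

 {\rm(a)} $\mathcal J(y,\beta)\ll H\big(1+\frac{y\sqrt V}{T(1+H|\beta|)}\big)^{-A}$ and $\mathcal J(0,\beta)\ll H/(1+H|\beta|)$.

 {\rm(b)} $\int_\R|\mathcal J(y,\beta)|^2d\beta\ll H/(y\sqrt V)$.

 {\rm(c)} If $\beta\ll1/H$ and $y>0$, then $\mathcal J(y,\beta)=H\sum_\pm e(\pm2y\widetilde V^{1/2})\,\Omega_\pm(y\sqrt V)$ with $(z\partial_z)^k\Omega_\pm(z)\ll z^{-1/2}$.
\end{lemma}

\begin{proof}
 The number $\pi\mathcal J(y,\beta)$ is the Fourier transform, at a point of length $2y$, of the function $W(|x|^2)e(\beta|x|^2)$ on $\R^2$. Its support has area $O(H)$ and each derivative costs a factor $O(T(1+H|\beta|)/\sqrt V)$. This gives the first bound in (a), and the second follows from one integration by parts in $u$. Part (b) follows from Plancherel's identity and $J_0(z)\ll z^{-1/2}$.

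 If $T$ is bounded, then under the hypothesis of (c) the quotient $\mathcal J/H$ is a Schwartz function of $y\sqrt V$ with bounded seminorms, and we can take $\Omega_-=0$. Otherwise $u\asymp V$ on the support of $W$. Using Hankel functions, write $J_0(4\pi z)=\sum_\pm e(\pm2z)\iota_\pm(z)$ with $(z\partial_z)^k\iota_\pm(z)\ll z^{-1/2}$ for $z>0$. The substitution $\sqrt u=\widetilde V^{1/2}+\upsilon\sqrt V/T$ gives the stated formula with
 \[
  \Omega_\pm(z)=\int e(\pm2z\upsilon/T)\,a_\pm(z,\upsilon)\,d\upsilon,
 \]
 where $a_\pm$ has bounded support in $\upsilon$ and all its derivatives $(z\partial_z)^k\partial_\upsilon^la_\pm$ are $O(z^{-1/2})$. The powers of $z/T$ produced by $z\partial_z$ are removed by integrating by parts in $\upsilon$.
\end{proof}

Given $1\le Y\le X$, we set
\begin{equation}\label{QM}
 \bQ=(Y^{1/d}\bH)^{1/2},\qquad\bT^*=X^\epsilon\bT,\qquad\bM=X^{2\epsilon}Y^{1/d}\bT,
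\end{equation}
and for $|q|\asymp\bQ$ we introduce the coordinates
\[
 x(q,b)=(\tau,\xi)=\big(-\bM b/q,\ \bT^*\bQ/|q|\big)\in\R^d\times\R^d.
\]
The Jacobian of this map is $\asymp MT^*/Q^2=X^{3d\epsilon}/D$. Counting first $q$ and then $b$, the number of pairs $q,b\in n^{-1}\OO$ with $|q|\asymp\bQ$ and $x(q,b)$ in a given box of sides $(\bU,\bU)$ is
\begin{equation}\label{count}
 \ll\Big(1+\frac{UQ}{T^*}\Big)\Big(1+\frac{UQ}M\Big)\le\big(1+U\sqrt{DY}\big)\big(1+U\sqrt{D/Y}\big).
\end{equation}

\begin{lemma}\label{wave}
 Let $W$ be admissible, $c=2(\widetilde\bV/\bV)^{1/2}$, $\sigma\in\Sigma$ and $\beta\ll1/\bH$, and fix $C\ge1$. There is a trigonometric polynomial $f\lea X$ on $\R^{2d}$, periodic in $\tau$ modulo $n\bM\OO$, with the following properties.

 {\rm(i)} For real $q,b$ with $\bQ/C\le|q|\le C\bQ$, up to a negligible error,
 \[
  G^\sigma(q,b,\beta)=\operatorname{sgn}\Big(\prod_jq_j\Big)H^{1/2}f\big(x(q,b)\big).
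 \]

 {\rm(ii)} Its frequencies have the form $\big(s^2,\ cs+O(1/\bT)\big)$ with $s\in[-1,1]^d$.

 {\rm(iii)} The mean value of $|f|^4$ on any box of sides $(\bM,\bT^*)$ is $\lea Y$.
\end{lemma}

\begin{proof}
 In Lemma~\ref{voronoi} put $s=\sqrt{m/\bM}$. Since $\bM\bV=(\bT^*\bQ)^2$, we have $-mb/q=s^2\tau$ and $\sqrt{m\bV}/|q|=s\xi$. The terms with $s\notin[0,1]^d$ are negligible by Lemma~\ref{bessel}(a). Take out the sign and the factor $H^{1/2}$. By Lemma~\ref{bessel}(c), a term with $m\ne0$ becomes a sum, over the $2^d$ choices of signs for the coordinates of $s$, of $e(s^2\tau+cs\xi)$ times a function of $\xi/\bT^*\asymp1$. This function and its derivatives are $\lea(M\,\N s)^{-1/2}$, the power of $X^\epsilon$ being independent of the order. For $m=0$ the corresponding bound is $O(1)$. Multiply these functions by a fixed smooth cutoff, expand them in Fourier series in $\xi/\bT^*$, and discard the frequencies exceeding $X^\epsilon$. This defines $f$ and proves (i) and (ii).

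 For (iii) we use the classical fourth moment argument for curves (cf.\ \cite{Fe}). By the triangle inequality it suffices to treat $\sum_mc_me(s^2\tau+cs\xi)$, where the signs are fixed, $|s|\asymp\bU$ for some $\bU\le1$, and $|c_m|\le(MU)^{-1/2}$. Integrate the fourth power over a period in $\tau$, and in $\xi$ against a majorant of the box whose Fourier transform is supported in $|\cdot|\le1/\bT^*$. Only the quadruples $m,\ m+h+k,\ m+h,\ m+k$ with
 \[
  \sqrt m+\sqrt{m+h+k}-\sqrt{m+h}-\sqrt{m+k}\ll\bM^{1/2}/\bT
 \]
 survive. The absolute value of the left-hand side is $\asymp|hk|(\bU^2\bM)^{-3/2}$, so $hk\ll\bU^3\bM^2/\bT$. There are $O(U^2M)$ values of $m$, and $O(U^4M^2)$ quadruples with $hk=0$. Dividing $h$ into dyadic ranges, Lemma~\ref{basic} gives $\lea U^3M^2/T$ pairs with $hk\ne0$. The mean value is therefore
 \[
  \lea(MU)^{-2}\big(U^4M^2+U^5M^3/T\big)\lea Y.\qedhere
 \]
\end{proof}

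\section{Mean value estimates}

Lemma~\ref{wave} requires $\beta\ll1/\bH$. The invariance of $G$ allows us to reach this situation in many ways. For $t\in n\OO$ let $\gamma_t=\left(\begin{smallmatrix}1+nt&t\\n&1\end{smallmatrix}\right)\in\Gamma(n)$. Note that $\rho\in\Gamma_1\sigma$ implies $\rho\gamma_t\in\Gamma_1\sigma$.

\begin{lemma}\label{move}
 Let $g,\rho\in\SL_2(\R)^d$, and suppose that $z=\rho^{-1}g(i/\bH)$ satisfies $\Im z\asymp Y^{1/d}$ with $1\le Y\le X$. Then there are $\gg Y$ elements $t\in n\OO$, all with $t-\Re z\ll Y^{1/d}$, such that
 \[
  g=\rho\gamma_t\,g(q,b,\beta)\qquad\text{with}\quad|q|\asymp\bQ,\quad b\ll\bQ,\quad\beta\ll1/\bH,
 \]
 where $\bQ$ is given by \eqref{QM}.
\end{lemma}

\begin{proof}
 Put $y=\Im z$ and $g'=\gamma_t^{-1}\rho^{-1}g$. We have $j(\rho^{-1}g,i/\bH)=(\bH y)^{-1/2}\exp(i\phi)$ for some $\phi\in\R^d$. The cocycle relation gives
 \[
  j(g',i/\bH)=n(y/\bH)^{1/2}(s-i)\exp(i\phi),\qquad s=\frac{t+1/n-\Re z}y.
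 \]
 Require $1\le|s_j|\le C$, with the sign of $s_j$ chosen so that $s_j\sin\phi_j\cos\phi_j\le0$. For a large constant $C$ this allows $\gg Y$ values of $t$. For them $|s\sin\phi-\cos\phi|\ge1$, so both $j(g',i/\bH)$ and its imaginary part have absolute value $\asymp(y/\bH)^{1/2}$. In particular the lower left entry of $g'$ has no zero coordinate, and $g'=g(q,b,\beta)$ for some $q,b,\beta$. As $j(g',i/\bH)=-q(\beta+i/\bH)$, we obtain $|q|\asymp\bQ$ and $\beta\ll1/\bH$. Finally,
 \[
  -\frac bq-\frac1{q^2(\beta+i/\bH)}=\gamma_t^{-1}z=-\frac1n+\frac1{n^2y(s-i)}
 \]
 shows that $b/q\ll1$.
\end{proof}

Fix a fundamental domain for $\R^d/\OO$, and let $\mathfrak M(Y)$ be the set of its points $\alpha$ for which $\alpha+i/\bH$ has height $Y$. Let $\rho=\left(\begin{smallmatrix}a&*\\q&b\end{smallmatrix}\right)\in\Gamma_1\sigma$ be the matrix in \eqref{height}. We have $q\ne0$, since otherwise the norm of $\Im\rho^{-1}(\alpha+i/\bH)$ would be $O(1/H)$. With $\beta=\alpha-a/q$, condition \eqref{height} reads
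\begin{equation}\label{arc}
 |q|(1+\bH|\beta|)\asymp(\bH/Y^{1/d})^{1/2}.
\end{equation}
In particular $Y\ll H$. Using \eqref{flip} and Lemma~\ref{voronoi}, we write $G(\alpha)=G_0(\alpha)+G_1(\alpha)$, where $G_0$ is the term $m=0$.

\begin{lemma}\label{arcs}
 For admissible $W$,
 \begin{equation}\label{minor}
  \int_{\mathfrak M(Y)}|G(\alpha)|^4\,d\alpha\lea H^2Y(1+Y/D).
 \end{equation}
 Moreover $G_0\ll(HY)^{1/2}$ on $\mathfrak M(Y)$, and
 \begin{equation}\label{major}
  \int_{\mathfrak M(Y)}|G_1(\alpha)|^2\,d\alpha\lea H/Y\qquad\text{if }DY\ge1.
 \end{equation}
\end{lemma}

\begin{proof}
 Apply Lemma~\ref{move} to $g=\un(\alpha)$. Each $\alpha\in\mathfrak M(Y)$ gives $\gg Y$ distinct quadruples $(\sigma,q,b,\beta)$, and each quadruple determines $\alpha$. So the integral in \eqref{minor} is
 \[
  \ll\frac1Y\sum_\sigma\int_{\beta\ll1/\bH}\ \sum_{\substack{q,b\in n^{-1}\OO\\|q|\asymp\bQ,\ b\ll\bQ}}|G^\sigma(q,b,\beta)|^4\,d\beta.
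 \]
 The function $f$ of Lemma~\ref{wave} has bounded frequencies. Hence $f=f*\phi$ for a fixed Schwartz function $\phi$, and $|f|^4\ll|f|^4*|\phi|$. The points $x(q,b)$ lie in a box of sides $\ll(\bM,\bT^*)$, and by \eqref{count} each unit cube contains $O(D+Y)$ of them. So the inner sum is $\lea H^2(D+Y)MT^*Y\lea H^3Y^2(1+Y/D)$, and \eqref{minor} follows.

 The bound for $G_0$ comes from Lemma~\ref{bessel}(a) and \eqref{arc}. These also show that in $G_1$ we may keep only the terms with $m\le\bM'=X^{2\epsilon}\bT/Y^{1/d}$. After this truncation we extend, by positivity, the integral to all $\beta\in\R^d$ and the sum to all $b\in n^{-1}\OO/nq\OO$. The sum over $b$ detects a congruence modulo $nq\mathfrak d^{-1}$, and each class contains $O(1+M'/\N q)$ values of $m$. By Lemma~\ref{bessel}(b) and \eqref{dyad}, the integral in \eqref{major} is
 \[
  \lea\sum_{0\ne q\ll(\bH/Y^{1/d})^{1/2}}\frac{\N q+M'}{(\N q)^2}\sum_{0\ne m\le\bM'}\frac{H\,\N q}{(X\,\N m)^{1/2}}
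  \lea\Big(\sqrt{\frac HY}+\frac TY\Big)\sqrt{\frac HY}.
 \]
 The last expression equals $HY^{-1}\big(1+(DY)^{-1/2}\big)$.
\end{proof}

We also need a local version of the fourth moment.

\begin{lemma}\label{local}
 Let $W$ be admissible. Let $\mathcal P$ be a measurable set of real pairs $(q,b)$ such that all the points $\sigma_0(-b/q+i\bH/q^2)$ are within bounded distance of one point of height $Y\le X$. Then
 \[
  \int_{\mathcal P}|G^{\sigma_0}(q,b,0)|^4\,dq\,db\lea H^3Y^2.
 \]
\end{lemma}

\begin{proof}
 These points are $g(i/\bH)$ with $g=\sigma_0g(q,b,0)$. Lemma~\ref{move} applies to all of them with the same $\rho\in\Gamma_1\sigma$, and the resulting values of $t$ lie in a set of $O(Y)$ elements independent of $(q,b)$. For each such $t$ write $g=\rho\gamma_t\,g(q',b',\beta')$. Then $G^{\sigma_0}(q,b,0)=G^\sigma(q',b',\beta')$. Comparing first columns, for fixed $t$ the map $(q,b)\mapsto(q',b')$ is linear and preserves the measure. Since each $(q,b)$ is counted $\gg Y$ times, the integral is
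 \[
  \ll\int_{|q'|\asymp\bQ,\ b'\ll\bQ}\ \sup_{\beta'\ll1/\bH}|G^\sigma(q',b',\beta')|^4\,dq'\,db'.
 \]
 For fixed $\beta'$, Lemma~\ref{wave} bounds this by $\lea H^2YQ^2=H^3Y^2$. The supremum is removed with Sobolev's inequality in $\bH\beta'$, because applying $H_j^{-1}\partial/\partial\beta_j'$ to $e(-\beta'\widetilde\bV)G^\sigma$ only replaces $W$ by another admissible weight.
\end{proof}

\section{A short exponential sum}

We now fix the remaining parameters:
\[
 L=\Theta^{9/2},\qquad R=LD^{-1/2},\qquad K=R^4\eta^{-8}=\Theta^{26}D^{2/3}.
\]
From here on $\bQ$, $\bM$ and $x(q,b)$ correspond to $Y=L^2$ in \eqref{QM}, so $Q^2=HL^2$. By \eqref{range} we have $\Theta^{3/2}\le R\le\Theta^6$, $RD\ge1$ and $K\ge\Theta^{24}$. Choose $1\le\bR\le\bT$ of norm $R$, and put
\[
 \bB=\frac{\bT^*\bQ}{\bM\bR}=\frac{X^{-\epsilon}\bQ}{L^{2/d}\bR}.
\]
Then $Q/B=X^{d\epsilon}L^2R$ and $Q=X^{1/3}D^{1/6}L$. Hence, for $\epsilon$ small,
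\begin{equation}\label{numer}
 \frac{K^{15}(Q/B)^5}Q=X^{5d\epsilon-1/3}\Theta^{453}D^{22/3}\le X^{5d\epsilon-1/3}\Theta^{497}\le1.
\end{equation}
It is the inequality $3\cdot497<1495$ that dictates our choice of $\Theta$.

Define
\[
 P_1=KQ/B,\qquad P_2=K,\qquad P_3=K^2,\qquad P_4=B/K^4.
\]
Their product is $Q$. Since $B\ge K^{15}$ by \eqref{numer}, all of them are at least $K$ and the intervals $(P_k,2P_k]$ are disjoint. Consider the ideals $\mathfrak p_1\mathfrak p_2\mathfrak p_3\mathfrak p_4$, where $\mathfrak p_k$ is a prime with $P_k<\N\mathfrak p_k\le2P_k$ having a totally positive generator congruent to $1$ modulo $n$. By the unit theorem, each of these ideals has a totally positive generator $q\equiv1\pmod n$ with $q\asymp\bQ$. Choose one for each ideal and call the resulting set $\mathcal Q$. The prime ideal theorem for ray classes gives
\begin{equation}\label{Lambda}
 \Lambda:=\sum_{q\in\mathcal Q}\#(\OO/q\OO)^\times\gg Q^2(\log X)^{-4}.
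\end{equation}
As $q$ is coprime to $\mathfrak d$, the character $a\mapsto e(a/q)$ of $\OO/q\OO$ is primitive. We write $\bar b$ for the inverse of $b$ modulo the denominator, and we interpret an exponential containing $\bar b$ as zero if the inverse does not exist. In this section and the next, subscripts on $q,u,b,h,x$ label different elements, not coordinates.

\begin{lemma}\label{vdc}
 Let $0\le k\le3$, let $q_0,\dots,q_k\in\mathcal Q$ be pairwise coprime, and let $u_i\in\OO$ and $\mu_i\in\{\pm1,\pm2\}$. Uniformly for $b_0\in\R^d$ and $\omega$ in a bounded subset of $C_c^\infty(\R^d)$,
 \[
  \mathcal S:=\sum_{b\in n\OO}\omega\Big(\frac{b-b_0}{\bB}\Big)\prod_{i=0}^ke\Big(\frac{\mu_i\,\overline{(b+u_i)}}{q_i}\Big)\ll BK^{-1/2}.
 \]
\end{lemma}

\begin{proof}
 For $1\le i\le k$ let $\mathfrak r_i$ be the factor $\mathfrak p_{i+1}\cdots\mathfrak p_4$ of $q_i$, and for $k<i\le3$ let $\mathfrak r_i=\OO$. Write $(q_0\cdots q_k)=\mathfrak r_1\mathfrak r_2\mathfrak r_3\mathfrak s$. Then
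 \[
  \N\mathfrak r_1\ll\frac BK,\qquad\N\mathfrak r_2\ll\frac B{K^2},\qquad\N\mathfrak r_3\ll\frac B{K^4},\qquad
  B\ll\N\mathfrak s\ll Q\Big(\frac QB\Big)^3K^7\le\frac{B^2}{K^8},
 \]
 the last inequality being \eqref{numer}. By the Chinese remainder theorem, the product of exponentials factors into functions bounded by $1$ and periodic modulo $\mathfrak r_1$, $\mathfrak r_2$, $\mathfrak r_3$ and $\mathfrak s$. The last one is a product over $\mathfrak p\mid\mathfrak s$ of functions $\psi_{\mathfrak p}\big(1/(b+u_{\mathfrak p})\big)$, with $\psi_{\mathfrak p}$ a nontrivial additive character of $\OO/\mathfrak p$.

 Suppose that $\Pi$ is bounded and periodic modulo $\mathfrak r=\mathfrak r_i$, and that $A$ is bounded and supported in a box of sides $\ll\bB$. By Minkowski's theorem and Lemma~\ref{basic} there are $\asymp B/\N\mathfrak r$ elements $h\in n\mathfrak r$ with $|h|\le\bB$. Averaging over these shifts and applying Cauchy's inequality,
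 \[
  \Big|\frac1B\sum_b\Pi(b)A(b)\Big|^2\ll\frac{\N\mathfrak r}B+\mathbb E_h\Big|\frac1B\sum_bA(b+h)\overline{A(b)}\Big|,
 \]
 where $\mathbb E_h$ is the mean over $0\ne h\in n\mathfrak r$ with $|h|\le2\bB$. Using this with $\mathfrak r_1$, $\mathfrak r_2$ and $\mathfrak r_3$ in turn,
 \begin{equation}\label{three}
  |\mathcal S/B|^8\ll K^{-4}+\mathbb E_{h_1,h_2,h_3}\,|\mathcal S(h_1,h_2,h_3)|/B.
 \end{equation}
 Here $\mathcal S(h_1,h_2,h_3)$ is a sum, with a smooth weight of the same kind, of $\prod_{\mathfrak p\mid\mathfrak s}\psi_{\mathfrak p}(\mathcal R_{\mathfrak p}(b))$. The rational function $\mathcal R_{\mathfrak p}$ is the third difference of $1/(b+u_{\mathfrak p})$ with steps $h_1,h_2,h_3$, and at most eight classes are omitted for each $\mathfrak p$.

 If $\mathfrak p\nmid h_1h_2h_3$, then $\mathcal R_{\mathfrak p}$ has at most eight poles, all simple, and it has at least one. Indeed, a difference with step $h\ne0$ can cancel all the poles only if the set of poles is invariant under translation by $h$, which is impossible because the characteristic is large. Weil's bound for rational functions (see \cite{Bo}) shows that the complete sum modulo $\mathfrak p$, twisted by any additive character, is $O(\N\mathfrak p^{1/2})$. For the remaining primes we use the trivial bound. Since $\mathfrak s$ has $O(1)$ prime factors, Poisson summation and Lemma~\ref{basic} give
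 \[
  \mathcal S(h_1,h_2,h_3)\ll\frac B{\N\mathfrak s}\Big(1+\frac{\N\mathfrak s}B\Big)(\N\mathfrak s)^{1/2}\prod_{i=1}^3\N(\mathfrak s,h_i)\ll\frac B{K^4}\prod_{i=1}^3\N(\mathfrak s,h_i).
 \]
 A divisor $\mathfrak g$ of $\mathfrak s$ is coprime to $\mathfrak r_i$, so it divides a proportion $O(1/\N\mathfrak g)$ of the $h_i$. Hence each factor $\N(\mathfrak s,h_i)$ has bounded mean, and the right-hand side of \eqref{three} is $O(K^{-4})$.
\end{proof}

\section{A bilinear estimate}

The saving over the exponent $2/3$ comes from the following result.

\begin{proposition}\label{bilinear}
 Let $G$ and $G'$ be associated with two admissible weights. Then
 \[
  \mathcal B:=\sum_{q\in\mathcal Q}\ \sum_{a\in(\OO/q\OO)^\times}e(a/q)\,G(a/q)\overline{G'(a/q)}\lea\eta HQ^2.
 \]
\end{proposition}

We need some notation. Let $\mathcal X=\{x(q,b):q\in\mathcal Q,\ b\in n\OO\}$, and put $\Pi(x)=e(\bar b/q)$ for $x=x(q,b)$. Fix a real Schwartz function $\phi$ on $\R^{2d}$ with compactly supported Fourier transform, and $0\le\chi\in C_c^\infty(\R^{2d})$ with $\int\chi\phi^2=1$. For $v\in\R^{2d}$ write $\phi_v(x)=\phi((x-v)/\bR)$, where both components are divided by $\bR$, and define $\chi_v$ likewise. If $\chi_v$ does not vanish on $\mathcal X$, the second component of $v$ is $\asymp\bT^*$, because $\bR\le X^{-\epsilon}\bT^*$.

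Tile $\R^d$ with cubes of side $L^{-2/d}$. A \emph{block} $\mathcal V$ is the set of points $(\tau,\xi)$ with $\tau/\bM$ in one of these cubes and $\xi\asymp\bT^*$ in the range just mentioned. Its volume is $\lea T^2$.

Let $c,c'\asymp1$ be the vectors attached to the two weights in Lemma~\ref{wave}. Let $\psi(s)$ be a product of fixed real functions in $C_c^\infty(\R)$, equal to $1$ on a sufficiently large cube. For $h\in L^2(\R^d)$ define
\[
 (Eh)(x)=\int h(s)\psi(s)e(s^2\tau+cs\xi)\,ds,\qquad x=(\tau,\xi),
\]
and define $E'$ in the same way with $c'$. Finally, for $u\in\R^d$ let $\mathcal A_{v,u}$ be the operator of finite rank on $L^2(\R^d)$ given by
\[
 \langle\mathcal A_{v,u}h,h'\rangle=\sum_{x\in\mathcal X}\Pi(x)\chi_v(x)e(u\tau)\,(Eh)(x)\overline{(E'h')(x)}.
\]

\begin{lemma}\label{trace}
 For every block $\mathcal V$ and $u\ll1$ we have $\int_{\mathcal V}\|\mathcal A_{v,u}\|^4\,dv\lea T^2(\eta RD)^4$.
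\end{lemma}

\begin{proof}
 Let $\kappa=E\psi$, $\kappa'=E'\psi$ and $\langle x\rangle=\prod_j(1+|\tau_j|+|\xi_j|)$. The second derivative test, together with integration by parts when $|\xi_j|$ is much larger than $|\tau_j|$, shows that $\kappa$, $\kappa'$ and all their derivatives are $O(\langle x\rangle^{-1/2})$. By \eqref{count}, a box of sides $(\bU,\bU)$ with $1\le\bU\ll\bR$ contains $\ll(1+URD)(1+U/R)\ll URD$ points of $\mathcal X$. Hence, for any $x$,
 \begin{equation}\label{neigh}
  \sum_{x'\in\mathcal X,\ x'-x\ll\bR}1\ll R^2D
  \qquad\text{and}\qquad
  \sum_{x'\in\mathcal X,\ x'-x\ll\bR}\langle x-x'\rangle^{-1}\lea RD.
 \end{equation}

 Let $\varpi(v)\ge0$ be a smooth majorant of $\mathcal V$ depending only on the first component of $v$, adapted to the sides $L^{-2/d}\bM=X^\epsilon\bT^*$ of the block. From $\|\mathcal A\|^4\le\operatorname{tr}(\mathcal A\mathcal A^*\mathcal A\mathcal A^*)$ we get
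 \begin{equation}\label{tr}
  \int_{\mathcal V}\|\mathcal A_{v,u}\|^4dv\le R^2\sum_{x_1,\dots,x_4\in\mathcal X}\Pi(x_1)\overline{\Pi(x_2)}\Pi(x_3)\overline{\Pi(x_4)}\;\Xi(x_1,\dots,x_4),
 \end{equation}
 where, writing $x_i=x(q_i,b_i)=(\tau^{(i)},\xi^{(i)})$,
 \begin{multline*}
  \Xi=\kappa(x_1-x_2)\kappa'(x_2-x_3)\kappa(x_3-x_4)\kappa'(x_4-x_1)\\
  \times e\big(u(\tau^{(1)}-\tau^{(2)}+\tau^{(3)}-\tau^{(4)})\big)\,R^{-2}\int\varpi(v)\prod_{i=1}^4\chi_v(x_i)\,dv.
 \end{multline*}
 On the support of $\Xi$ all the differences $x_i-x_1$ are $\ll\bR$. Moreover, for each of the $O(Q)$ values of $q_1$, the variable $b_1$ lies in a box of sides $\ll L^{-2/d}\bQ$. So there are $O(H)$ choices of $x_1$. As a function of $\tau^{(1)}/\bT^*$ and of the differences $x_i-x_1$, the amplitude $\Xi$ and all its derivatives are bounded by a multiple of
 \[
  \Xi^*=\langle x_1-x_2\rangle^{-1}\langle x_3-x_4\rangle^{-1}+\langle x_2-x_3\rangle^{-1}\langle x_4-x_1\rangle^{-1}.
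 \]

 Call a quadruple diagonal if $(x_1,x_3)$ equals $(x_2,x_4)$ or $(x_4,x_2)$. In that case the formula for $\Xi$ gives $\Xi\ll\langle x_1-x_3\rangle^{-1}$. By \eqref{neigh}, the diagonal quadruples contribute $\lea HR^3D$ to \eqref{tr}.

 Next we check that distinct points of a quadruple in the support have coprime moduli. If $q_i=q_k$, then $\N(b_i-b_k)\ll RQ/M=X^{-2d\epsilon}$, which forces $x_i=x_k$. If $q_i\ne q_k$, then $\N(q_i-q_k)\ll RQ/T=\Theta^9$, while all their prime factors have norm at least $\Theta^{24}$.

 For the non-diagonal quadruples write $b_1=b$ and $b_i=b+u_i$. Given $q_1$, use a smooth partition of unity to divide the range of $b$ into $O(Q/(L^2B))$ boxes of sides $\asymp\bB$, and select $b_0\in n\OO$ in each of them. Fix the box and all the $q_i$ and $u_i$. The differences $\xi^{(i)}-\xi^{(1)}$ do not depend on $b$. The differences $\tau^{(i)}-\tau^{(1)}$ are affine functions of $b$ with slope
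 \[
  \bM\Big(\frac1{q_1}-\frac1{q_i}\Big)=\frac{\bM(\xi^{(1)}-\xi^{(i)})}{\bT^*\bQ}\ll\frac1{\bB},
 \]
 and the slope of $\tau^{(1)}/\bT^*$ is also $\ll1/\bB$. So the weight in the sum over $b$ is the value of $\Xi^*$ at $b_0$ times a function $\omega((b-b_0)/\bB)$ as in Lemma~\ref{vdc}.

 Group the equal points of the quadruple. Their signed multiplicities lie in $\{0,\pm1,\pm2\}$ and are not all zero. A point of multiplicity zero only imposes a coprimality condition, whose removal adds $O(B/K)$ terms. By Lemma~\ref{vdc}, the sum over $b$ is therefore $O(BK^{-1/2})$ times the value of $\Xi^*$ at $b_0$. By \eqref{neigh}, the sum of these values over $q_i,u_i$ $(i=2,3,4)$ is $\lea RD\cdot R^2D\cdot RD$. Thus the non-diagonal quadruples contribute
 \[
  \lea R^2\cdot Q\cdot\frac Q{L^2B}\cdot BK^{-1/2}\cdot R^4D^3=HR^6D^3K^{-1/2}.
 \]
 Since $H=T^2D$, the two contributions add up to $T^2(RD)^4\big(R^{-1}D^{-2}+R^2K^{-1/2}\big)$. It remains to note that $R^{-1}D^{-2}=\eta^{9/2}$ and $R^2K^{-1/2}=\eta^4$.
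\end{proof}

\begin{proof}[Proof of Proposition~\ref{bilinear}]
 Represent the class $a$ and its inverse $b$ modulo $q$ by elements of $n\OO$. Then $\left(\begin{smallmatrix}a&(ab-1)/q\\q&b\end{smallmatrix}\right)\in\Gamma(n)\sigma_0$, and $G(a/q)=G^{\sigma_0}(q,b,0)$ by \eqref{flip}. Let $f$ and $f'$ be given by Lemma~\ref{wave} with $Y=L^2$, $\sigma=\sigma_0$, $\beta=0$ and $C$ large. Up to a negligible error, $\mathcal B/H$ is the sum of $\Pi f\overline{f'}$ over $\mathcal X$ modulo the periods $n\bM\OO$ in $\tau$. Put $f_v=f\phi_v$ and $f'_v=f'\phi_v$. Inserting $1=R^{-2}\int\chi_v\phi_v^2\,dv$ and unfolding,
 \begin{equation}\label{Bv}
  \mathcal B\ll1+\frac H{R^2}\sum_{\mathcal V}\int_{\mathcal V}|\mathcal B_v|\,dv,
  \qquad
  \mathcal B_v=\sum_{x\in\mathcal X}\Pi(x)\chi_v(x)f_v(x)\overline{f'_v(x)},
 \end{equation}
 where $\mathcal V$ runs over the blocks whose cubes meet a fixed bounded fundamental domain of $n\OO$.

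 By Lemma~\ref{wave}(ii) and $\bR\le\bT$, the Fourier transform of $f_v$ is supported on points $(s^2+u,cs)$ with $s\ll1$ and $u\ll1/\bR$. Fourier inversion in these coordinates gives
 \[
  f_v(x)=\int_{u\ll1/\bR}e(u\tau)(Eh_u)(x)\,du\qquad\text{with}\quad\int\|h_u\|_2^2\,du\ll\|f_v\|_2^2,
 \]
 and similarly for $f'_v$. By Young's inequality,
 \begin{equation}\label{young}
  \mathcal B_v=\iint\langle\mathcal A_{v,u-u'}h_u,h'_{u'}\rangle\,du\,du'
  \ll\|f_v\|_2\|f'_v\|_2\int_{u\ll1/\bR}\|\mathcal A_{v,u}\|\,du.
 \end{equation}

 Let $\theta$ be the centre of the cube defining $\mathcal V$, and let $Y_{\mathcal V}$ be the height of $\sigma_0(\theta+iL^{-2/d})$. We claim that
 \begin{equation}\label{sumY}
  Y_{\mathcal V}\ll L^2\qquad\text{and}\qquad\sum_{\mathcal V}Y_{\mathcal V}\lea L^2.
 \end{equation}
 If $Y_{\mathcal V}=Y$, the bottom row $(l,l')$ of the matrix $\rho^{-1}\sigma_0$ from \eqref{height} has entries in $n^{-1}\OO$ and satisfies $|l(\theta+iL^{-2/d})+l'|\asymp(L^2Y)^{-1/(2d)}$. Hence $0\ne l\ll(L^2/Y)^{1/(2d)}$, which gives the first bound and leaves $O(LY^{-1/2})$ values of $l$. Also $l\theta'+l'\ll(L^2Y)^{-1/(2d)}$ for every $\theta'$ in the cube. For fixed $l$, the set of $\theta'$ satisfying this for some $l'$ is periodic modulo $\OO$ and has density $O(L^{-1}Y^{-1/2})$. So the cubes with $Y_{\mathcal V}=Y$ have total measure $O(1/Y)$. There are therefore $O(L^2/Y)$ of them, and the claim follows.

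 Enlarge $\mathcal V$ to $\mathcal V^+$ by tripling the cube and widening the range $\xi\asymp\bT^*$ by a factor $2$ at each end. Since $\bR\le X^{-\epsilon}\bT^*$, for $v\in\mathcal V$ the part of $f_v$ outside $\mathcal V^+$ is negligible. If $q>0$ and $x(q,b)\in\mathcal V^+$, then $-b/q+i\bH/q^2$ is within bounded distance of $\theta+iL^{-2/d}$. Cauchy's inequality and Lemma~\ref{local} now give
 \[
  \int_{\mathcal V}\|f_v\|_2^4\,dv\ll1+R^4\int_{\mathcal V^+}|f|^4\lea R^4D^{-1}HY_{\mathcal V}^2=R^4T^2Y_{\mathcal V}^2,
 \]
 and the same holds for $f'$. Combining this with \eqref{young}, Lemma~\ref{trace} and H\"older's inequality,
 \[
  \int_{\mathcal V}|\mathcal B_v|\,dv\lea R^{-1}\,(T^2)^{1/4}\,(R^4T^2Y_{\mathcal V}^2)^{1/2}\,T^{1/2}\eta RD=\eta R^2HY_{\mathcal V}.
 \]
 By \eqref{Bv} and \eqref{sumY}, $\mathcal B\lea\eta H^2L^2=\eta HQ^2$.
\end{proof}

\section{Proof of the main results}\label{s_proof}

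It remains to compare $S(\bT)$ with an average over the fractions $a/q$. Since $\vartheta$ is not a cusp form, its constant terms have to be dealt with. This is the purpose of the vanishing moments in \S\ref{s_arith}.

\begin{proof}[Proof of Proposition~\ref{critical}]
 We may assume that $T_1=\max T_j$, so $T_1\ge X^{1/(4d)}$. Let $\bH'=(X^\epsilon H_1,H_2,\dots,H_d)$. Let $\Omega(u)=\prod\omega(u_j)$, where $\omega\in C_c^\infty\big((-2,2)\big)$ is real and equals $1$ on $[-1,1]$. Put
 \[
  W(u)=\prod_jw_{T_j}(u_j/V_j)\qquad\text{and}\qquad W'(u)=\Omega\big((u-1-\bV)/\bH'\big),
 \]
 where the factors with $T_j=1$ are cut off smoothly on the negative axis. Then $W$ is admissible. Since $\bV+1\asymp\bV$, the weight $W'$ is a sum of $O(X^\epsilon)$ admissible weights. So Lemma~\ref{arcs} and Proposition~\ref{bilinear} hold for the associated functions $G$ and $G'$, with $\lea$ in place of $\ll$.

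 Give $\R^d/\OO$ total measure one. The trigonometric polynomial $\Psi(\alpha)=e(\alpha)G(\alpha)\overline{G'(\alpha)}$ has frequencies $k\in\OO$ with $|k|\le3\bH'$. Its integral is $S(\bT)$, because $W'(\lambda+1)=1$ whenever $\lambda\ge0$ and $W(\lambda)\ne0$. Define
 \[
  \delta(k)=\frac1\Lambda\sum_{q\in\mathcal Q}\ \sum_{a\in(\OO/q\OO)^\times}e(ak/q)
  \qquad\text{and}\qquad
  I(\alpha)=\sum_{k\in\OO}\delta(k)\,\Omega\Big(\frac k{3\bH'}\Big)e(-k\alpha).
 \]
 Then $\int I\Psi=\mathcal B/\Lambda\lea\eta H$ by Proposition~\ref{bilinear} and \eqref{Lambda}. We have to prove the same bound for $\int(1-I)\Psi$.

 We first show that
 \begin{equation}\label{jutila}
  \|1-I\|_2\lea1/L\qquad\text{and}\qquad\|I\|_\infty\lea1.
 \end{equation}
 We have $\delta(0)=1$. For $k\ne0$ the Ramanujan sum modulo $q$ is at most $\N(q,k)$ in absolute value, and an ideal $\mathfrak g$ divides $O(Q/\N\mathfrak g)$ elements of $\mathcal Q$. Hence $\delta(k)\lea1/Q$ for $0\ne k\ll\bH'$, and Parseval's identity gives $\|1-I\|_2^2\lea H/Q^2=L^{-2}$. For the second bound, Poisson summation gives
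 \[
  I(\alpha)\ll\frac{H'}\Lambda\sum_{q\in\mathcal Q}\ \sum_{a\in(\OO/q\OO)^\times}\ \sum_{y\in\mathfrak d^{-1}}\big|\widehat\Omega\big(3\bH'(\alpha-a/q-y)\big)\big|.
 \]
 As $\mathfrak d^{-1}/\OO$ is finite, it suffices to see that a box of sides $1/\bH$ contains $O(L^2)$ reduced fractions $a/q$ with $a\in\OO$ and $q\in\mathcal Q$. If $a'/q'$ is one of them, then $aq'-a'q\ll\bQ^2/\bH$ takes $O(L^2)$ values. Each value determines $q$ modulo $q'$, and so leaves $O(1)$ pairs $(a,q)$. This proves \eqref{jutila}.

 For $Y\le\Theta^3$, H\"older's inequality, \eqref{minor} and \eqref{jutila} give
 \[
  \int_{\mathfrak M(Y)}|(1-I)\Psi|\lea\frac HL\,\Theta^{3/2}\big(1+\Theta^3/D\big)^{1/2}\le H\big(\Theta^{-3}+\eta^{3/2}\big)\ll\eta H.
 \]

 For $Y>\Theta^3$ we have $DY\ge1$, and we write $G=G_0+G_1$ and $G'=G'_0+G'_1$. In the first coordinate both weights are supported on the positive axis, so the first factor of $\mathcal J(0,\beta)$ is a complete Fourier transform. It is $O(H_1|H_1\beta_1|^{A_0})$ for $W$, by the vanishing moments, and $O(H'_1|H'_1\beta_1|^{-A_0})$ for $W'$, by smoothness. Hence $G_0\overline{G'_0}\ll HH'X^{-\epsilon A_0}$ is negligible. By Lemma~\ref{arcs} and \eqref{jutila}, the other three products contribute
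 \[
  \lea\|1-I\|_2\,(HY)^{1/2}(H/Y)^{1/2}+\|1-I\|_\infty\frac HY\lea\frac HL+\frac H{\Theta^3}\ll\eta H.
 \]
 Summing over the $O(\log X)$ values of $Y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
 We may assume that $X$ is large. Here $X_+=Z=X$. Apply Lemma~\ref{dissect} with $T_0=X^{1/3}\Theta$. The error is $\lea X^{2/3}/\Theta$, and there remain $O(\log^dX)$ vectors $\bT$. By Proposition~\ref{spectral}, those with $T\le X^{1/3}\Theta^{-2}$ give $C_FX$ with an error $\lea X^{2/3}/\Theta+X^{5/8}$. The rest satisfy \eqref{range} and are covered by Proposition~\ref{critical}. Thus
 \[
  N_F(\bV)-C_FX\lea X^{2/3-1/1495},
 \]
 and the theorem follows on taking $\epsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
 We have $1\le Z\le X\le X_+$. Take $T_0=Z^{1/3}$ in Lemma~\ref{dissect} and apply Proposition~\ref{spectral} to every remaining term. Since $X=(X_+Z)^{1/2}$, this gives
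 \[
  N_F(\bV)-C_FX\lea XZ^{-1/3}+X_+^{1/2}Z^{1/6}=2(XX_+)^{1/3},
 \]
 and $\epsilon$ is arbitrary.
\end{proof}

\end{document}
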